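\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\B{{\mathcal B}}
\def\F{{\mathcal F}}
\def\Hc{{\mathcal H}}
\def\Ok{{\mathcal O}}
\def\Sm{{\mathcal S}}
\def\Zy{{\mathcal Z}}
\def\CH{{\rm CH}}
\def\cl{{\rm cl}}
\def\id{{\rm id}}
\def\div{{\rm div}}
\def\Hom{{\rm Hom}}
\def\Spec{{\rm Spec}\,}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{Nonproper intersections and motivic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
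A cycle on a smooth variety can be pulled back only along morphisms that meet it properly. We adjoin the missing pullbacks freely, subject only to the identities that hold in the proper case, and prove that the homology groups of the resulting complex are Bloch's higher Chow groups. This holds with integer coefficients over any field, although neither rational equivalence nor algebraic simplices enter the definition.

It follows that motivic cohomology is the universal theory with cycle classes: any theory with weak purity and cycle classes receives a unique compatible morphism from it, whether or not the theory is homotopy invariant. We also prove that associativity of an intersection product alone forces rational equivalence in codimension at least three.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field and let $\Sm$ be the category of smooth quasi-projective $k$-schemes. Assume that $f\colon Y\to X$ is a morphism in $\Sm$ and that $\mu\in\Zy^p(X)$ is a cycle of codimension $p$. We say that $f$ meets $\mu$ \emph{properly} if $f^{-1}|\mu|$ has codimension at least $p$. In that case there is a pullback cycle $f^*\mu\in\Zy^p(Y)$. When $f$ is the diagonal of $Y\times Y$ and $\mu=\mu_1\times\mu_2$, this is the proper intersection $\mu_1\cdot\mu_2$. In the nonproper case the classical theory, \cite{Fult}, gives a pullback modulo rational equivalence. It is functorial and the product is associative, but local invariants such as multiplicities are lost.

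Several theories retain more. St\"uckrad and Vogel, \cite{SV}, constructed a nonproper intersection cycle in $\P^n$, and Tworzewski, \cite{Twor}, defined local intersection numbers. Andersson, Eriksson, Samuelsson Kalm, Wulcan, and Yger, \cite{aeswy1,aeswy2}, embedded the cycles in a group $\B(Y)$ of generalized cycles and found a product on $\B(\P^n)$ that carries these numbers and satisfies B\'ezout's formula; see also \cite{ASW}. Their products are not associative, \cite[Section~8]{aeswy2}. One is led to ask whether some theory finer than the classical one has the same formal properties. Samuel's theorem that rational equivalence is the finest adequate relation, \cite{Sam}, does not answer this, since it presupposes a moving lemma and direct images.

In this paper we determine the universal theory in which every pullback exists. Let $C^p_n(Y)$ be the free abelian group on the symbols
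\begin{equation}\label{symbol}
(Y\to X_0\to X_1\to\cdots\to X_n;\ Z),
\end{equation}
where $X_j\in\Sm$, and $Z\subset X_n$ is an irreducible subvariety of codimension $p$ that is met properly by each $X_j\to X_n$. \emph{There is no condition on $Y\to X_0$.} The face $d_j$ omits $X_j$, and the last face also pulls $Z$ back to $X_{n-1}$. With $\partial=\sum(-1)^jd_j$ we get a complex $C^p(Y)$, which is strictly contravariant in $Y$ by composition. A symbol $(f;Z)$ in degree $0$ is a formal pullback. The symbols in degree $1$ identify formal and actual pullbacks in the proper case, and the higher symbols are the evident relations among these identifications.

\begin{thm}\label{main}
For all $Y\in\Sm$ and $p,n\ge0$ there is a natural isomorphism
$$
H_n\big(C^p(Y)\big)\simeq \CH^p(Y,n)
$$
with Bloch's higher Chow group. For $n=0$ it takes $(f;Z)$ to the Chow class $f^*[Z]$.
\end{thm}

The case $n=0$ says that if $G$ is a contravariant functor from $\Sm$ to abelian groups, then any family of homomorphisms $\Zy^p(X)\to G(X)$ that respects proper pullbacks factors through the Chow groups. In particular, the proper pullback has no functorial extension to the groups $\B(X)$, or to any other groups that contain the cycles.

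The main content is in positive degrees. Higher Chow groups, \cite{Bl1}, and motivic cohomology, \cite{MVW}, are defined by means of cycles on products with algebraic simplices or cubes, so that the affine line is made contractible from the start. By Theorem~\ref{main} this step is not needed. All these groups, including their torsion, are determined by ordinary cycles and their proper pullbacks.

This gives a universal property of motivic cohomology. Let $E$ be any complex of presheaves of abelian groups on $\Sm$. Write $H^i(X,E)=H^i(E(X))$, and for a closed set $V\subset X$ let $H^i_V(X,E)$ be the cohomology of the homotopy fibre of $E(X)\to E(X\setminus V)$. We say that $E$ satisfies \emph{weak purity} in codimension $p$ if
\begin{equation}\label{purity}
H^i_V(X,E)=0\quad\text{when } i<2p \text{ and } {\rm codim}\,V\ge p.
\end{equation}
This is a cohomological form of the dimension principle for currents. A \emph{cycle class} in $E$ is a family of elements $\cl(Z)\in H^{2p}_Z(X,E)$, one for each $X$ and each irreducible $Z\subset X$ of codimension $p$, extended linearly, such that
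\begin{equation}\label{cyclass}
f^*\cl(Z)=\cl(f^*Z)\quad\text{in } H^{2p}_{f^{-1}Z}(X',E)
\end{equation}
whenever $f\colon X'\to X$ meets $Z$ properly. Let $\Z(p)$ denote the complex of presheaves of derived Zariski sections of Voevodsky's motivic complex of weight $p$.

\begin{thm}\label{main2}
Assume that $k$ is perfect and that $E$ satisfies \eqref{purity}. Then the morphisms $\Z(p)\to E$ in the derived category of presheaves on $\Sm$ are in natural bijection with the cycle classes in $E$. In particular, a cycle class determines natural maps
$$
\CH^p(X,n)\to H^{2p-n}(X,E),\quad n\ge0,
$$
which for $n=0$ take $[Z]$ to the image of $\cl(Z)$.
\end{thm}

Bloch, \cite{Bl2}, constructed higher cycle class maps from weak purity together with homotopy invariance; see also \cite{GL}. Without homotopy invariance, Chatzistamatiou and R\"ulling, \cite{CR}, obtain the maps for $n=0$ in theories with direct images and products. The framework of \cite{AHI,Tang} also dispenses with homotopy invariance, and uses descent, blow-up excision, and stability under $\P^1$-suspension instead. Theorem~\ref{main2} requires none of these structures. Another consequence of Theorem~\ref{main} is that the symbols \eqref{symbol} compute the rational $K$-theory of every commutative algebra over a field, singular or not; see Corollary~\ref{singular}.

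Our last result concerns a single variety, with no functoriality assumed.

\begin{thm}\label{main3}
Assume that $k$ is infinite and that $Y\in\Sm$. Let $\phi$ be an additive map from the cycles on $Y$ to an associative ring such that $\phi(\mu_1)\phi(\mu_2)=\phi(\mu_1\cdot\mu_2)$ whenever $\mu_1$ and $\mu_2$ intersect properly. Then $\phi$ vanishes on all cycles of codimension $p\ge3$ that are rationally equivalent to zero.
\end{thm}

Thus the failure of associativity in \cite{aeswy2} cannot be repaired, on any projective manifold of dimension at least three, by changing the product or by enlarging the class of generalized cycles. The bound $p\ge 3$ is sharp.

The heart of the paper is the proof that homotopy invariance holds automatically. For homotopies parametrized by $\P^1$ it comes from the additivity of divisors of binary forms, formally evaluated at the zero form. A cycle parametrized by $\A^1$ can be closed up at infinity, but the closure need no longer be met properly by the $X_j$. A difficulty of the same kind occurs in Bloch's localization theorem, \cite{Bl3}. We remove it by modifying all $X_j$ at infinity along $X_0$. The modification does not commute with the face $d_0$, so it only shows that a certain operator is nilpotent. That operator is also idempotent, and hence zero.

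Section~\ref{prel} collects standard material. In Section~\ref{param} we add parameters to the complex, and Section~\ref{base} contains the main construction. Theorem~\ref{main} is proved in Section~\ref{hi}, Theorem~\ref{main2} in Section~\ref{motivic}, and Theorem~\ref{main3} in Section~\ref{assoc}. We end with some examples in Section~\ref{exsec}.

\section{Preliminaries}\label{prel}

We fix $p\ge0$. The category $\Sm$ is taken to be small, and it contains the empty scheme. Everything in Sections~\ref{prel}--\ref{hi} holds, with the same proofs, if $\Sm$ is replaced by the category of smooth affine $k$-schemes.

\subsection{Cycles and pullbacks}\label{cycles}
We use the following facts about smooth schemes from \cite[Chapters~1, 6, and~8]{Fult}. If both $f$ and $f\circ g$ meet $\mu$ properly, then $g^*f^*\mu=(f\circ g)^*\mu$. If $f$ is flat, then $f^*$ is the flat pullback. Flat pullback is defined on singular schemes as well, and it commutes with finite direct images in fibre squares.

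We say that an open set is \emph{big} if its complement has codimension greater than $p$. A cycle of codimension $p$ on a big open set has a unique extension to the whole scheme. If a morphism is flat on a big open set, then the preimage of any closed set of codimension at least $p$ has codimension at least $p$.

Let $X_0\to\cdots\to X_n$ be a chain of smooth schemes and let $T$ be an affine space. A cycle $\mu\in\Zy^p(X_n\times T)$ is \emph{good} if it is met properly by $X_j\times T\to X_n\times T$ for each $j$. We use the same letter for a morphism and for its product with an identity.

\subsection{Higher Chow groups}\label{hcg}
Let $\square^m=\A^m$. Its faces, $\square^m$ included, are obtained by setting some coordinates equal to $0$ or $1$. The cycles of codimension $p$ on $X\times\square^m$ that intersect all faces properly form a cubical group. Its quotient by the degenerate cycles is a complex $z^p(X,\bullet)$ with homology $\CH^p(X,\bullet)$, see \cite[Theorem~4.7]{Lev}. For any cubical abelian group, the quotient by the degenerate elements is a natural direct summand.

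Given finitely many morphisms $f_i\colon X_i\to X$ in $\Sm$, let $z^p_{\{f_i\}}(X,\bullet)$ be the subcomplex given by the cycles that are met properly by $X_i\times F\to X\times\square^m$ for all $i$ and all faces $F$. We need the moving lemma of Bloch and Levine.

\begin{thm}\label{moving}
The inclusion $z^p_{\{f_i\}}(X,\bullet)\subset z^p(X,\bullet)$ is a quasi-isomorphism.
\end{thm}

This is \cite[Theorem~1.10]{KL}. It is stated there for the cycles that intersect $S\times F$ in codimension at least $p-e(S)$, where $S$ runs through finitely many irreducible locally closed subsets of $X$ and $e(S)\ge0$. To get our formulation, assume that the $X_i$ are connected, stratify $f_i(X_i)$ by sets $S$ over which the fibres have constant dimension, and put $e(S)=\dim X_i-\dim f_i^{-1}S$.

\subsection{Homology of a category}\label{cat}
Let $\Hc$ be a small category and let $G$ be a contravariant functor from $\Hc$ to abelian groups. Then $H_*(\Hc;G)$ is the homology of the simplicial group
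$$
l\mapsto\bigoplus_{\xi_0\to\cdots\to\xi_l}G(\xi_l).
$$
A functor $F\colon\Hc\to\Hc$ and a natural homomorphism $\alpha\colon G\to G'\circ F$ induce a map $(F,\alpha)_*\colon H_*(\Hc;G)\to H_*(\Hc;G')$, which is additive in $\alpha$. If $\nu\colon F'\to F$ is a natural transformation, then
\begin{equation}\label{nat}
(F',\nu^*\alpha)_*=(F,\alpha)_*.
\end{equation}
Indeed, a chain homotopy is obtained by mapping $(\xi_0\to\cdots\to\xi_l;\mu)$ to the prism
$$
\sum_j(-1)^j\big(F'\xi_0\to\cdots\to F'\xi_j\to F\xi_j\to\cdots\to F\xi_l;\ \alpha\mu\big).
$$

\subsection{Pointed Weil restrictions}\label{weil}
Let $Q$ be smooth. By a \emph{pointed cover} of $Q$ we mean a finite locally free morphism $\Sigma\to Q$ with a section $o$. Then $\Ok_\Sigma=\Ok_Q\oplus J_\Sigma$, where $J_\Sigma$ is the ideal of $o$.

\begin{lma}\label{free}
Assume that $Q$ is affine and that $L$ is a commutative $\Ok(Q)$-algebra, not necessarily unital, that is finite as a module. Then there are a pointed cover $\Sigma$ of $Q$ and a surjective algebra homomorphism $J_\Sigma\to L$.
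\end{lma}

\begin{proof}
Let $b_1,\ldots,b_r$ generate the module $L$. There are monic polynomials $\chi_i$ without constant term such that $\chi_i(b_i)=0$. Take $\Ok(\Sigma)=\Ok(Q)[x_1,\ldots,x_r]/(\chi_i(x_i))$ with the section $x=0$, and map $x_i$ to $b_i$.
\end{proof}

Let $P$ be smooth and affine, and let $f\colon X_0\to X$ be a $P$-morphism between schemes in $\Sm$ that are smooth over $P$. We let $X^\Sigma$ be the scheme over $P\times Q$ whose points with values in a $P\times Q$-scheme $U$ are the pairs of $P$-morphisms
\begin{equation}\label{points}
x_0\colon U\to X_0,\qquad x\colon\Sigma\times_QU\to X,\qquad\text{such that } x\circ o=f\circ x_0.
\end{equation}
It is the fibre product over $X$ of $X_0$ and a Weil restriction of $X$, and so it exists, see \cite[Section~7.6]{BLR}. If $Q$ is affine, then $X^\Sigma$ is quasi-projective, \cite[Proposition~A.5.8]{CGP}, and it is affine if in addition $X_0$ and $X$ are. The construction is covariant in the arrow $X_0\to X$, contravariant in $\Sigma$, and commutes with base change in $P$ and $Q$. The constant maps $x$ give a section of the projection $\pi\colon X^\Sigma\to X_0\times Q$.

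\begin{lma}\label{smooth}
(i) If $\Sigma'\subset\Sigma$ is a closed embedding of pointed covers, then $X^\Sigma\to X^{\Sigma'}$ is smooth. In particular $\pi$ is smooth.

(ii) If a morphism from $X_0\to X$ to $X_0'\to X'$ over $P$ consists of smooth maps, then $X^\Sigma\to X'^{\Sigma}$ is smooth.
\end{lma}

\begin{proof}
Let $U_0\subset U$ be a square-zero extension of affine schemes. In (i) we are given compatible maps to $X$ from $\Sigma_{U_0}$ and $\Sigma'_U$. They glue to a map from the union, which is defined in the affine scheme $\Sigma_U$ by a square-zero ideal. This map extends to $\Sigma_U$ since $X$ is smooth over $P$. For the statement about $\pi$ take $\Sigma'=o(Q)$.

In (ii) we first lift $x_0$ to $U$, using that $X_0\to X_0'$ is smooth. Then $x$ is prescribed on the union of $\Sigma_{U_0}$ and $o(U)$, and it lifts to $\Sigma_U$ since $X\to X'$ is smooth.
\end{proof}

\section{Cycles with parameters}\label{param}

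Fix $Y$. For an affine space $T$ let $D(T)$ be the complex defined as $C^p(Y)$, but with good cycles on $X_n\times T$ instead of on $X_n$. Thus $D(\A^0)=C^p(Y)$. If $\F$ is a finite set of affine subspaces of $T$, let $D_\F(T)\subset D(T)$ be the subcomplex given by the cycles that are also met properly by $X_j\times F\to X_n\times T$ for all $j$ and all $F\in\F$.

Let $Q$ be an affine space, let $q\in Q(k)$, and let $\rho\colon Q\times T\to T$ be flat. We get a chain map $\Theta_q\colon D(T)\to D(T)$ by making $Q$ a part of the chain:
\begin{equation}\label{theta}
\Theta_q(Y\to X_0\to\cdots\to X_n;\mu)=(Y\to X_0\times Q\to\cdots\to X_n\times Q;\rho^*\mu),
\end{equation}
where $Y\to Q$ is the constant map $q$. Put $\rho_q=\rho(q,\cdot)\colon T\to T$. Consider the subcomplex on which the composites of $\rho_q$ and $X_j\times T\to X_n\times T$ meet $\mu$ properly. There the prism
\begin{equation}\label{prism}
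\sum_j(-1)^j\big(Y\to X_0\to\cdots\to X_j\xrightarrow{(\id,q)}X_j\times Q\to\cdots\to X_n\times Q;\ \rho^*\mu\big)
\end{equation}
is defined, and it is a chain homotopy between $\Theta_q$ and $\rho_q^*$.

\begin{lma}\label{faces}
The inclusion $D_\F(T)\subset D(T)$ is a homotopy equivalence.
\end{lma}

\begin{proof}
Take $Q=T$ and $q=0$, and let $\rho$ be the addition. Since $Q\times F\to T$ is flat for each $F\in\F$, the image of $\Theta_0$ lies in $D_\F(T)$. Moreover $\rho_0=\id$, so \eqref{prism} is defined on all of $D(T)$, and it preserves $D_\F(T)$.
\end{proof}

The next two sections are devoted to the following statement.

\begin{prop}\label{invariance}
For each affine space $T$, the pullback $C^p(Y)\to D(T)$ under the projections $X_n\times T\to X_n$ is a quasi-isomorphism.
\end{prop}

\section{Moving the base point}\label{base}

Throughout this section $Y$, the affine space $T$, and an integer $m\ge0$ are fixed.

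\begin{df}\label{family}
A \emph{family} is a diagram
$$
\xi=(Y\to X_0\to\cdots\to X_m\to P),
$$
where $P$ is smooth and affine and each $X_j\in\Sm$ is smooth over $P$. A \emph{morphism} $\xi\to\xi'$ consists of maps $X_j\to X_j'$ and $P\to P'$, commuting with all the given maps, such that over some big open set $P^\circ\subset P$ the map $P\to P'$ is flat and the maps $X_j\to X'_j\times_{P'}P$ are smooth.
\end{df}

Flat preimages of big open sets are big, so the families form a category $\Hc_m$. Let $G_T(\xi)$ be the group of good cycles on $X_m\times T$. For a morphism of families each $X_j\to X_j'$ is flat on a big open set. By Section~\ref{cycles} good cycles therefore pull back to good cycles, and $G_T$ is a contravariant functor on $\Hc_m$.

For $a\in k$ let $\xi\times(\A^1,a)$ be the family $X_\bullet\times\A^1\to P\times\A^1$ in which $Y\to\A^1$ is the constant map $a$. An element of $G_{\A^1\times T}(\xi)$ is the same thing as an element of $G_T(\xi\times(\A^1,a))$. This gives a map
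$$
\iota_a\colon H_*(\Hc_m;G_{\A^1\times T})\to H_*(\Hc_m;G_T).
$$

\begin{prop}\label{key}
The map $\iota_a$ is independent of $a$.
\end{prop}

\subsection{The closure at infinity}
For $N\ge1$ let $I\subset\Ok_{\P^1}$ be the ideal of the divisor $N\cdot\infty$, and let $\Lambda=\Spec(\Ok_{\P^1}\oplus I)$. This pointed cover of $\P^1$ consists of two copies of $\P^1$ glued along $N\cdot\infty$, and $o$ is the first copy. For a family $\xi$ we apply Section~\ref{weil} to each arrow $f_j\colon X_0\to X_j$. We get a chain $X_0^\Lambda\to\cdots\to X_m^\Lambda$ with compatible maps
$$
\pi\colon X_j^\Lambda\to X_0\times\P^1,\qquad e\colon X_j^\Lambda\to X_j\times\P^1,
$$
where $e$ is evaluation on the second copy. The map $\pi$ is smooth. Over $\A^1$ we have $X_j^\Lambda=(X_0\times_PX_j)\times\A^1$, so $e$ is smooth there. Over the subscheme $N\cdot\infty$ we have $e=f_j\circ\pi$. Thus $X_j^\Lambda$ is a dilatation in the sense of N\'eron, cf.\ \cite[Section~3.2]{BLR}.

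For $\mu\in G_{\A^1\times T}(\xi)$ let $\bar\mu$ be the closure in $X_m^\Lambda\times T$ of the cycle $e^*\mu$, which is defined over $\A^1$.

\begin{lma}\label{closure}
For each $\mu\in G_{\A^1\times T}(\xi)$ the cycle $\bar\mu$ is good if $N$ is large enough.
\end{lma}

\begin{proof}
Let $W=|\mu|$, write $f=f_m$, and let $W_0=f^{-1}W\subset X_0\times\A^1\times T$. Let $\overline W$ and $\overline W_0$ be their closures over $\P^1$, and let $W_\infty=\overline W_0\setminus W_0$. Since $\mu$ is good, $W_\infty$ has codimension greater than $p$ in $X_0\times\P^1\times T$. We claim that for large $N$ the part of $|\bar\mu|$ over $\infty$ is contained in $\pi^{-1}W_\infty$. The lemma follows from the claim, because on each $X_j^\Lambda\times T$ the map $\pi$ is smooth, and so is $e$ over $\A^1$.

Let $g$ be a coordinate on $\P^1\setminus\{0\}$ that vanishes at $\infty$. Cover $(X_0\times\{\infty\}\times T)\setminus W_\infty$ by finitely many affine open sets $U\subset X_0\times(\P^1\setminus\{0\})\times T$ that are disjoint from $\overline W_0$, such that $f(U)$ lies in an affine open set $U'$. Let $w_1,\ldots,w_r$ define $\overline W$ in $U'$. The common zeros of the $f^*w_i$ in $U$ lie in $\{g=0\}$. By the Nullstellensatz,
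$$
g^M=\sum_i b_i\,f^*w_i
$$
for some $b_i\in\Ok(U)$, and we can use the same $M$ for all $U$. Let $N>M$. Near a point of $\pi^{-1}U$ over $\infty$ the differences $e^*w_i-\pi^*f^*w_i$ are divisible by $g^N$. Hence
$$
\sum_i\pi^*b_i\cdot e^*w_i=g^Mu,
$$
where $u=1$ on $\{g=0\}$. The function $u$ vanishes on $e^{-1}W$, where $g\ne0$, and therefore on $|\bar\mu|$. So the point is not in $|\bar\mu|$, which proves the claim.
\end{proof}

A morphism $\xi\to\xi'$ induces maps $X_j^\Lambda\to X_j'^{\Lambda}$ that are flat over $P^\circ$, by Lemma~\ref{smooth}(ii). The pullback of a cycle with no component over $\infty$ therefore has no component over $\infty$. It follows that $\mu\mapsto\bar\mu$ commutes with pullback under morphisms of families, and that
$$
G^N(\xi)=\{\mu\in G_{\A^1\times T}(\xi);\ \bar\mu\text{ is good}\}
$$
is a subfunctor. By Lemma~\ref{closure}, each class in $H_*(\Hc_m;G_{\A^1\times T})$ comes from $H_*(\Hc_m;G^N)$ for some $N$. For the rest of the section we fix $N$.

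\subsection{Summation over a divisor}
We will sum the fibres of $\bar\mu$ over a variable divisor in $\P^1$. Since $X_m^\Lambda$ is not a product over $\P^1$, we need the following data.

\begin{df}\label{datum}
A \emph{summation datum} $(Q,q,\Sigma,S,\epsilon)$ consists of
\begin{itemize}
\item[(a)] an affine space $Q$, a point $q\in Q(k)$, and a pointed cover $\Sigma$ of $Q$;
\item[(b)] a big open set $Q^\circ\subset Q$ and an effective Cartier divisor $S\subset Q^\circ\times\P^1$ that is finite and flat over $Q^\circ$ and flat over $\P^1$;
\item[(c)] a $Q$-morphism $\epsilon\colon S\to\Sigma$ such that $\epsilon^*$ maps $J_\Sigma$ onto $I_S:=I\cdot\Ok_S$, both considered as sheaves on $Q^\circ$.
\end{itemize}
\end{df}

It is essential that $q$ need not belong to $Q^\circ$. By (a) we have a functor
$$
F\colon\Hc_m\to\Hc_m,\qquad F\xi=(Y\to X_0^\Sigma\to\cdots\to X_m^\Sigma\to P\times Q),
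$$
where $Y\to X_0\times\{q\}\to X_0^\Sigma$ is given by the constant maps. Since $S$ is flat over $\P^1$, the ideal $I_S$ is the pullback of $I$. By (c) we thus have a surjection $\Ok_S\oplus(J_\Sigma\otimes\Ok_S)\to\Ok_S\oplus I_S$, that is, a closed embedding $\Lambda\times_{\P^1}S\subset\Sigma\times_QS$ of pointed covers of $S$. It gives the second of the maps
\begin{equation}\label{span}
X_j^\Sigma\xleftarrow{\ \beta\ }X_j^\Sigma\times_QS\xrightarrow{\ \gamma\ }X_j^\Lambda .
\end{equation}
Here $\beta$ is finite and flat over $Q^\circ$. The map $\gamma$ is flat, since it factors through a smooth map to $X_j^\Lambda\times_{\P^1}S$ by Lemma~\ref{smooth}(i).

For $\mu\in G^N(\xi)$ let $\alpha\mu$ be the extension to $X_m^\Sigma\times T$ of the cycle $\beta_*\gamma^*\bar\mu$, which is defined over $Q^\circ$. The maps \eqref{span} are compatible as $j$ varies, and the maps $\beta$ form fibre squares. Over $Q^\circ$ the preimage of $|\alpha\mu|$ in $X_j^\Sigma\times T$ is therefore contained in $\beta(\gamma^{-1}V_j)$, where $V_j$ is the preimage of $|\bar\mu|$ in $X_j^\Lambda\times T$. This set has codimension at least $p$, and $Q^\circ$ is big. Hence $\alpha\mu$ is good. Moreover, $\alpha$ commutes with pullback under morphisms of families; it is enough to check this over $P^\circ\times Q^\circ$, where it is flat base change. We thus have a map
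$$
\tau(Q,q,\Sigma,S,\epsilon):=(F,\alpha)_*\colon H_*(\Hc_m;G^N)\to H_*(\Hc_m;G_T).
$$

\begin{lma}\label{rules}
Let $(Q,q,\Sigma,S,\epsilon)$ be a summation datum.

(i) If $S=S'+S''$, where $S'$ and $S''$ satisfy (b), then
$$
\tau(Q,q,\Sigma,S,\epsilon)=\tau(Q,q,\Sigma,S',\epsilon|_{S'})+\tau(Q,q,\Sigma,S'',\epsilon|_{S''}).
$$

(ii) Let $(Q',q',\Sigma',S',\epsilon')$ be another datum. Assume that $u\colon Q\to Q'$ maps $q$ to $q'$ and restricts to a flat map $Q^\circ\to Q'^\circ$ with $S=u^*S'$. Assume also that $v\colon u^*\Sigma'\to\Sigma$ is a morphism of pointed covers that is a closed embedding over $Q^\circ$, and that $\epsilon=v\circ u^*\epsilon'$. Then the two data have the same $\tau$.
\end{lma}

\begin{proof}
In (i) the restrictions satisfy (c), since $I_S$ maps onto $I_{S'}$ and $I_{S''}$. The three functors $F$ are equal. Pull back the exact sequence
$$
0\to\Ok_{S''}(-S')\to\Ok_S\to\Ok_{S'}\to0
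$$
to $(X_m^\Sigma\times_QS)\times T$. It stays exact, and all its terms are flat over $X_m^\Lambda\times T$. So it is still exact after restriction to the preimage of any subvariety of $X_m^\Lambda\times T$. Hence $\gamma^*\bar\mu$ is the sum of the corresponding cycles for $S'$ and $S''$. Thus $\alpha=\alpha'+\alpha''$.

In (ii), $v$ induces maps $X_j^\Sigma\to X_j^{\Sigma'}\times_{Q'}Q$, which are smooth over $Q^\circ$ by Lemma~\ref{smooth}(i). They take constant maps to constant maps, and $u(q)=q'$. They therefore define a natural morphism of families $\nu\colon F\xi\to F'\xi$. By flat base change $\alpha=\nu^*\alpha'$ over $Q^\circ$, and hence everywhere. Now apply \eqref{nat}.
\end{proof}

\subsection{Binary forms}

\begin{proof}[Proof of Proposition~\ref{key}]
Put $d=p+1$. Let $Q_1$ and $Q_2$ be the affine spaces of binary forms in $(z_0,z_1)$ of degree $d+1$ and $d$, respectively, each pointed by the zero form. For $i=1,2$ the set $Q_i^\circ=Q_i\setminus\{0\}$ is big, and the universal zero divisor $S_i\subset Q_i^\circ\times\P^1$ satisfies (b). Since $Q_i^\circ$ is quasi-affine, the sheaf $I_{S_i}$ on $Q_i^\circ$ is generated by finitely many global sections. By the Cayley--Hamilton theorem they are integral over $\Ok(Q_i^\circ)=\Ok(Q_i)$, so the nonunital algebra that they generate is finite. Lemma~\ref{free} gives $\Sigma_i$ and $\epsilon_i$ that satisfy (c). We obtain maps
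$$
\tau_i=\tau(Q_i,0,\Sigma_i,S_i,\epsilon_i),\quad i=1,2,
$$
which do not involve $a$.

Next let $Q_3=Q_3^\circ=\A^1$, pointed by $a$, and let $S_3$ be the graph $z_1=sz_0$ of the inclusion $\A^1_s\subset\P^1$. Let $\Sigma_3=\Lambda|_{\A^1}$, and let $\epsilon_3$ be the inclusion of the second copy. For this datum $\alpha\mu=e^*\mu$, and $e$ is a natural morphism of families $F\xi\to\xi\times(\A^1,a)$. By \eqref{nat} its map $\tau_3$ is $\iota_a$, applied to the classes from $H_*(\Hc_m;G^N)$. It is therefore enough to prove that
\begin{equation}\label{sum}
\tau_1=\tau_2+\tau_3.
\end{equation}

Let $Q=Q_3\times Q_2$, $q=(a,0)$, and $Q^\circ=Q_3\times Q_2^\circ$. Let $u_2$ and $u_3$ be the projections onto $Q_2$ and $Q_3$, and let
$$
u_1\colon Q\to Q_1,\qquad u_1(s,h)=(z_1-sz_0)h.
$$
All three maps preserve the base points. They are flat on $Q^\circ$; for $u_1$ this holds because it is a quasi-finite map there between smooth varieties of the same dimension $d+2$. From now on $S_i$, $\Sigma_i$, and $\epsilon_i$ denote the pullbacks under $u_i$, with $S_i$ taken over $Q^\circ$. Then $S_1=S_2+S_3$.

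It remains to find a common pointed cover. Let $L$ be the finite nonunital $\Ok(Q)$-algebra
$$
L=\big\{(b_1,b_2,b_3)\in J_{\Sigma_1}\times J_{\Sigma_2}\times J_{\Sigma_3};\ (\epsilon_1^*b_1)|_{S_i}=\epsilon_i^*b_i,\ i=2,3\big\}.
$$
Its formation commutes with localization. Over an affine open subset of $Q^\circ$ the maps $J_{\Sigma_i}\to I_{S_i}$ and $I_{S_1}\to I_{S_i}$ are surjective. Hence any one of $b_1,b_2,b_3$ can be completed there to an element of $L$, so the three projections of $L$ are surjective over $Q^\circ$. By Lemma~\ref{free} there is a pointed cover $\Sigma$ of $Q$ with a surjection $J_\Sigma\to L$. The projections give morphisms $v_i\colon\Sigma_i\to\Sigma$ that are closed embeddings over $Q^\circ$. The map $\epsilon=v_1\circ\epsilon_1$ satisfies (c), and by the definition of $L$ its restriction to $S_i$ is $v_i\circ\epsilon_i$. Lemma~\ref{rules}(ii) now gives
$$
\tau_i=\tau(Q,q,\Sigma,S_i,\epsilon|_{S_i}),\quad i=1,2,3,
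$$
and \eqref{sum} follows from Lemma~\ref{rules}(i).
\end{proof}

\section{Homotopy invariance and higher Chow groups}\label{hi}

\begin{proof}[Proof of Proposition~\ref{invariance}]
Write $T=T'\times\A^1$. By induction it is enough to see that the pullback $r^*\colon D(T')\to D(T)$ under the projection $r$ is a quasi-isomorphism. The map
$$
\rho\colon\A^1\times T\to T,\qquad\rho(s,t',t)=(t',st),
$$
is flat, so \eqref{theta} defines chain maps $\Theta_0$ and $\Theta_1$ on $D(T)$. By \eqref{prism}, $\Theta_1$ is the identity on homology.

Let $i\colon T'\to T$ be the inclusion of $\{t=0\}$ and let $\F=\{i(T')\}$. Then $r^*$ takes values in $D_\F(T)$, the map $i^*\colon D_\F(T)\to D(T')$ is defined, and $i^*r^*=\id$. By \eqref{prism} the restriction of $\Theta_0$ to $D_\F(T)$ is homotopic to $r^*i^*$. In view of Lemma~\ref{faces}, $r^*$ is injective on homology and $\Theta_0$ is a projection onto its image. It therefore suffices to prove that
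\begin{equation}\label{nilp}
(\Theta_1-\Theta_0)^{n+1}=0\quad\text{on } H_n(D(T)).
\end{equation}

Consider the bisimplicial group
$$
B_{l,m}=\bigoplus_{\xi_0\to\cdots\to\xi_l\text{ in }\Hc_m}G_T(\xi_l).
$$
The simplicial operators in $l$ are those of Section~\ref{cat}. The operators in $m$ omit or repeat the $j$th scheme in all the families, and the last face pulls back the cycle. Let $X_{u,j}$ be the $j$th scheme in $\xi_u$. On the diagonal of $B$ we define a map to $D(T)$ by
\begin{equation}\label{diag}
(\xi_0\to\cdots\to\xi_n;\mu)\mapsto(Y\to X_{0,0}\to X_{1,1}\to\cdots\to X_{n,n};\mu).
\end{equation}
The cycle is good for this chain, since $X_{j,j}\to X_{n,j}$ is flat on a big open set. The map \eqref{diag} is simplicial. It has a simplicial section, obtained by considering a chain as a family over $P=\Spec k$ and taking all $\xi_u$ equal to it, with identity morphisms. Hence \eqref{diag} is surjective on homology.

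The functor $\xi\mapsto\xi\times(\A^1,a)$ and the pullback $\rho^*\colon G_T\to G_{\A^1\times T}$ define a bisimplicial endomorphism $\widetilde\Theta_a$ of $B$, which corresponds to $\Theta_a$ under \eqref{diag}. By the Eilenberg--Zilber theorem there is a natural first quadrant spectral sequence
$$
E^1_{m,l}=H_l(\Hc_m;G_T)\ \Longrightarrow\ H_{l+m}({\rm diag}\,B).
$$
On $E^1$ we have $\widetilde\Theta_a=\iota_a\circ\rho^*$. By Proposition~\ref{key}, $\widetilde\Theta_1-\widetilde\Theta_0$ vanishes on $E^1$, and hence on $E^\infty$. The filtration of $H_n({\rm diag}\,B)$ has $n+1$ graded pieces, so $(\widetilde\Theta_1-\widetilde\Theta_0)^{n+1}$ vanishes on this group. This proves \eqref{nilp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\F_m$ be the set of faces of $\square^m$. Then $m\mapsto D_{\F_m}(\square^m)$ is a cubical object in complexes. Let $A_{\bullet,m}$ be its quotient by the degenerate part, and let $A(Y)$ be the total complex of $A_{\bullet,\bullet}$. We have chain maps
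\begin{equation}\label{zigzag}
C^p(Y)=A_{\bullet,0}\ \longrightarrow\ A(Y)\ \longleftarrow\ z^p(Y,\bullet),
\end{equation}
where the second one is $\mu\mapsto(\id_Y;\mu)$. We claim that both are quasi-isomorphisms.

By Proposition~\ref{invariance} and Lemma~\ref{faces}, the map from the constant cubical object $C^p(Y)$ to $D_{\F_m}(\square^m)$ is a quasi-isomorphism for each $m$. The same then holds for the nondegenerate quotients, since they are natural direct summands. Thus $A_{\bullet,m}$ is acyclic for $m>0$, which settles the first map.

For the second one notice that
$$
A_{n,\bullet}=\bigoplus_{Y\to X_0\to\cdots\to X_n}z^p_{\{X_j\to X_n\}}(X_n,\bullet).
$$
Let $A^+(Y)\subset A(Y)$ be obtained by adding $Y\to X_n$ to the list of morphisms in each summand. By Theorem~\ref{moving} the old and the new summand are both quasi-isomorphic subcomplexes of $z^p(X_n,\bullet)$. Hence $A^+(Y)\to A(Y)$ is a quasi-isomorphism. Pullback to $Y$ defines an augmentation $A^+_{\bullet,m}\to z^p(Y,m)$. The augmented complex is contracted by
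\begin{equation}\label{extra}
(Y\to X_0\to\cdots\to X_n;\mu)\mapsto(Y\xrightarrow{\id}Y\to X_0\to\cdots\to X_n;\mu)
\end{equation}
together with $\mu\mapsto(\id_Y;\mu)$. So $z^p(Y,\bullet)\to A^+(Y)$ is a quasi-isomorphism, and the claim follows.

Finally, let $f\colon Y'\to Y$ be a morphism. By Theorem~\ref{moving} each class in $\CH^p(Y,n)$ has a representative $\mu$ in $z^p_{\{f\}}(Y,n)$, and its pullback is the class of $f^*\mu$. The boundary of $(Y'\xrightarrow{\id}Y'\xrightarrow{f}Y;\mu)$ in $A(Y')$ is $(f;\mu)-(\id_{Y'};f^*\mu)$. Thus the isomorphism is natural, and for $n=0$ it is as stated.
\end{proof}

\begin{remark}
The proof uses that the closure of a cycle at infinity is again a cycle. For this reason it does not apply to analytic cycles on arbitrary complex manifolds.
\end{remark}

\section{Relation to motivic cohomology}\label{motivic}

In this section $k$ is perfect. We first lift Theorem~\ref{main} to complexes of presheaves.

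\begin{prop}\label{presheaf}
There is an isomorphism $C^p\simeq\Z(p)[2p]$ in the derived category of presheaves on $\Sm$.
\end{prop}

\begin{proof}
Let $\Phi(X)$ be the group of cycles of codimension $p$ on $X\times\A^p$ that are quasi-finite over $X$. All base changes meet such cycles properly, so $\Phi$ is a presheaf. By theorems of Friedlander, Suslin, and Voevodsky, \cite[Theorems~16.7 and~19.8]{MVW}, the complex $\Phi(X\times\Delta^\bullet)$ is Zariski locally quasi-isomorphic to the motivic complex shifted by $2p$, and its inclusion in Bloch's complex of $X\times\A^p$ is a quasi-isomorphism locally on $X$. By the usual double complex argument, cf.\ \cite[Theorem~4.7]{Lev}, we can use cubes modulo degeneracies in both complexes.

Define $A'(Y)$ as $A(Y)$, with $\A^p\times\square^m$ in place of $\square^m$. The proof of Theorem~\ref{main} shows that $C^p(Y)$ and $z^p(Y\times\A^p,\bullet)$ map quasi-isomorphically to $A'(Y)$. Let $A''(Y)\subset A'(Y)$ be given by the cycles in $\Phi(X_n\times\square^m)$. We have maps of complexes of presheaves
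$$
\Phi(Y\times\square^\bullet)\longleftarrow A''(Y)\longrightarrow A'(Y)\longleftarrow C^p(Y).
$$
The first is a quasi-isomorphism by \eqref{extra}. On homology the second is induced by the inclusion of $\Phi(Y\times\square^\bullet)$ in $z^p(Y\times\A^p,\bullet)$, so it is a local quasi-isomorphism.

It remains to see that $C^p$ satisfies Zariski descent. Fix $Y$, and for $U\subset Y$ open consider the subcomplex of $A(U)$ given by chains of open sets $U\subset U_0\subset\cdots\subset U_n\subset Y$. It is a presheaf in $U$. By \eqref{extra} it maps quasi-isomorphically to $z^p(U,\bullet)$, and so by \eqref{zigzag} also to $A(U)$. Descent thus follows from Bloch's localization theorem, \cite{Bl3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
For a chain $\sigma=(X_0\to\cdots\to X_n)$ and a good irreducible $Z\subset X_n$, let $V\subset X_0$ be the preimage of $Z$. Consider the presheaves
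\begin{equation}\label{repr}
C^p_n=\bigoplus_{\sigma,Z}\Z[\Hom(-,X_0)]\ \supset\ C'_n=\bigoplus_{\sigma,Z}\Z[\Hom(-,X_0\setminus V)].
\end{equation}
They are projective. By Proposition~\ref{presheaf} the group of morphisms $\Z(p)\to E$ is therefore $H^{2p}$ of the complex $\Hom^\bullet(C^p,E)$.

The groups $C'_n(Y)$ are generated by the symbols for which the image of $Y$ does not meet $Z$. They form a subcomplex, which is contracted by \eqref{extra}, since the pullback to $Y$ is zero. So $C'$ is an acyclic complex of projective presheaves in nonnegative homological degrees, and $\Hom^\bullet(C',E)$ is acyclic. We may thus replace $\Hom^\bullet(C^p,E)$ by the homotopy fibre of its restriction map to $\Hom^\bullet(C',E)$.

By Yoneda's lemma this fibre is the product total complex of a double complex with columns indexed by $n\ge0$, where the $n$th column has cohomology $\prod_{\sigma,Z}H^*_V(X_0,E)$. By \eqref{purity} there is no such cohomology below degree $2p$. Hence $H^{2p}$ of the total complex is the kernel of
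$$
\prod_{X,Z}H^{2p}_Z(X,E)\longrightarrow\prod_{f\colon X_0\to X_1,\,Z}H^{2p}_{f^{-1}Z}(X_0,E),
$$
the map that takes a family $\cl$ to the elements $f^*\cl(Z)-\cl(f^*Z)$. This kernel is the group of cycle classes. By construction, the morphism that corresponds to $\cl$ takes the class of $(\id_X;Z)$ to the image of $\cl(Z)$.
\end{proof}

The definition of $C^p(Y)$ makes sense for any $k$-scheme $Y$. Chow groups of singular varieties were defined by means of maps to smooth ones in \cite{Fult75}. The derived version of this construction for rings is the \emph{lisse motivic cohomology} of Elmanto and Morrow, \cite{EM}. In both cases the input is the finished theory on smooth varieties. We can now start from ordinary cycles instead.

\begin{cor}\label{singular}
Let $R$ be any commutative algebra over a prime field $k$, and let $C^p(R)$ be the complex of symbols \eqref{symbol} with $Y=\Spec R$ and all $X_j$ affine. Then $H_n(C^p(R))$ is the lisse motivic cohomology of $R$ in degree $2p-n$ and weight $p$, and
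$$
K_n(R)\otimes\Q\simeq\bigoplus_{p\ge0}H_n\big(C^p(R)\big)\otimes\Q,\quad n\ge0.
$$
\end{cor}

\begin{proof}
For smooth $R$ the quasi-isomorphisms \eqref{zigzag} hold for affine as well as for quasi-projective chains. So Proposition~\ref{presheaf} holds for the affine version of $C^p$ on smooth algebras. By \eqref{repr} its terms are sums of presheaves represented by smooth affine schemes. Hence $R\mapsto C^p(R)$ is the derived left Kan extension of $\Z(p)[2p]$ from smooth algebras, which is the definition of the lisse theory.

Connective $K$-theory is also left Kan extended from smooth algebras, by a theorem of Bhatt and Lurie, see \cite[Appendix~A]{EHKSY}. On smooth algebras, rational $K$-theory is naturally the direct sum of the complexes $\Q(p)[2p]$, \cite[Theorem~5.3.10]{Riou}, \cite[Theorem~16.1.4]{CD}. The formula follows, since left Kan extension commutes with direct sums and rationalization.
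\end{proof}

If $R$ is local and $n\ge p$, then these groups agree with the motivic cohomology of $R$ constructed in \cite{EM}, by the comparison theorem in \cite[Section~1.3]{EM}.

\section{Associative products}\label{assoc}

This section is independent of the previous ones. We show that every principal divisor on a subvariety of codimension at least two is detected by the associative law.

\begin{proof}[Proof of Theorem~\ref{main3}]
Let $W\subset Y$ be irreducible of codimension $c=p-1\ge2$ and let $f\in k(W)^*$. We must prove that $\phi(\div f)=0$. Let $(\Ok,\mathfrak m)$ be the local ring of $Y$ along $W$.

Choose a line bundle $L$ such that $\mathcal I_W\otimes L$ is generated by a finite-dimensional space of sections, and let $s_1,s_2$ be general members, with divisors $D_1,D_2$. Then $D_1\cap D_2$ has codimension two. After trivializing $L$ we can extend $s_1,s_2$ to a regular system of parameters $s_1,\ldots,s_c$ of $\Ok$. Let $\tilde f\in\Ok$ be a lift of $f$ and put
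$$
\mathfrak q=(s_1-\tilde fs_2,s_3,\ldots,s_c)+\mathfrak m^2.
$$
Let $\mathcal J\subset\Ok_Y$ be the ideal sheaf of the closure of $\Spec(\Ok/\mathfrak q)$. Its zero set is $W$. Take $c-1$ general members $h_i$ of a finite-dimensional space of sections that generates a twist of $\mathcal J$. They give a basis of $\mathfrak q/\mathfrak m^2$, and their common zeros in $(D_1\cap D_2)\setminus W$ have codimension at least $c+1$ in $Y$.

Let $V$ be the component of $\{h_1=\cdots=h_{c-1}=0\}$ that contains $W$. Its local ring along $W$ is a discrete valuation ring in which $s_1$ and $s_2$ are uniformizers, and $s_1/s_2$ has residue $f$. Moreover, $W$ is the only prime divisor of $V$ contained in $D_1\cap D_2$. Hence
$$
D_1\cdot V=W+R_1,\qquad V\cdot D_2=W+R_2,
$$
where $R_1$ intersects $D_2$ properly and $R_2$ intersects $D_1$ properly. The associative law for $\phi(D_1)\phi(V)\phi(D_2)$ gives
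\begin{equation}\label{associator}
\phi(R_1\cdot D_2-D_1\cdot R_2)=\phi(D_1)\phi(W)-\phi(W)\phi(D_2).
\end{equation}

We claim that
\begin{equation}\label{tame}
R_1\cdot D_2-D_1\cdot R_2=\div f.
\end{equation}
This is a local statement, so we may assume that $s_1$ and $s_2$ are functions. The divisors of the tame symbols of $\{s_1,s_2\}$ along the prime divisors of $V$ have sum zero, see \cite{Kato}. Up to a sign, the tame symbol is $f$ along $W$. It is $s_2^{-\ell}$ along a component of $R_1$ of multiplicity $\ell$, it is $s_1^{\ell}$ along a component of $R_2$ of multiplicity $\ell$, and it is trivial elsewhere. This gives \eqref{tame}.

The right-hand side of \eqref{associator} does not depend on $f$. By \eqref{tame} we conclude that $\phi(\div f)=\phi(\div\, 1)=0$.
\end{proof}

\section{Examples}\label{exsec}

We begin with the simplest instance of the argument in Section~\ref{base}.

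\begin{ex}
Let $p=1$. For $g\in\Ok(Y)$ let $[g]\in H_0(C^1(Y))$ be the class of $(g\colon Y\to\A^1;\{0\})$. If $g$ is not a zero divisor, then $[g]$ is the class of $\div\, g$. The multiplication and the two projections $\A^2\to\A^1$ are flat, so $[gh]=[g]+[h]$ for all $g$ and $h$. Taking $h=0$ we get $[g]=0$. Thus the mere existence of the nonproper pullback $[0]$ kills the divisors of all regular functions.
\end{ex}

\begin{ex}
Let $X=Y\times\A^p$ and let $Z$ be the zero section. The group $GL_p(\Ok(Y))$ acts on $X$ and fixes $Z$. The symbols
$$
(Y\xrightarrow{0}X\xrightarrow{g_1}X\xrightarrow{g_2}\cdots\xrightarrow{g_n}X;\ Z)
$$
form a copy of its bar complex in $C^p(Y)$. Theorem~\ref{main} therefore gives homomorphisms
$$
H_n\big(GL_p(\Ok(Y)),\Z\big)\to\CH^p(Y,n)
$$
by an explicit formula, with no choice of cycles in general position.
\end{ex}

\begin{ex}
Let $E(X)=R\Gamma(X,\Omega^p_X)[-p]$, computed by the Godement resolution. This theory is not homotopy invariant. It satisfies \eqref{purity}, since $H^i_V(X,\Omega_X^p)=0$ for $i<{\rm codim}\,V$. By Theorem~\ref{main2} the fundamental classes in $H^p_Z(X,\Omega^p_X)$, see \cite{CR}, come from exactly one morphism $\Z(p)\to E$.
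\end{ex}

Next we consider Theorem~\ref{main3}. The obstruction is local, and it already appears for generically transversal intersections of smooth surfaces.

\begin{ex}
In a neighborhood of $0$ in $\C^3_{x,y,z}$ let $D_1=\{y=0\}$, $D_2=\{z=0\}$, and $W=D_1\cap D_2$. For $V=\{y=z\}$ formula \eqref{associator} says that $\phi(D_1)\phi(W)=\phi(W)\phi(D_2)$. For $V=\{y=xz\}$ it says that the two sides differ by $\phi([0])$. Hence $\phi([0])=0$. So no group of germs of currents at $0$ that contains the analytic cycles has an associative biadditive product that extends the proper intersection.
\end{ex}

\begin{ex}
Theorem~\ref{main3} fails for $p\le2$. Let $Y$ be connected and give $\Zy^0(Y)\oplus\Zy^1(Y)\oplus\Zy^2(Y)$ the following graded product. The cycle $Y$ is the unit, distinct prime divisors multiply by proper intersection, the square of a prime divisor is zero, and so are all products of total degree at least three. This ring is associative. The projection $\phi$ from all cycles onto it respects proper intersections and is injective in codimension at most two.
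\end{ex}

\begin{ex}
There is an associative product if proper intersections are only required to hold up to homology. On $\bigoplus_pC_0^p(Y)$ put
$$
(f;\mu)\,(g;\mu')=\big((f,g);\ \mu\times\mu'\big).
$$
With the usual identification of iterated products of schemes, this product is associative and commutes with all pullbacks. The cycles on $Y$ are embedded by $\mu\mapsto(\id_Y;\mu)$. The product of $\mu_1,\ldots,\mu_r$ is the formal pullback of $\mu_1\times\cdots\times\mu_r$ to the diagonal, which is the datum from which local intersection numbers are computed in \cite{Twor,aeswy2}. If the intersection is proper, then this product differs from $\mu_1\cdots\mu_r$ by the boundary of
$$
(Y\xrightarrow{\id}Y\to Y^r;\ \mu_1\times\cdots\times\mu_r).
$$
By Theorem~\ref{main} the induced ring $\bigoplus_pH_0(C^p(Y))$ is the Chow ring.
\end{ex}

\end{document}
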